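\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Main Theorem}

\newcommand{\eop}{\hspace*{\fill}{\footnotesize $\blacksquare$}\medskip}
\newcommand{\pf}{{\em Proof}.\quad}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\hW}{\mathcal{W}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PG}{\mathbf{PG}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}

\title[Skew translation quadrangles]{Parameters and classification of finite skew translation quadrangles}
\author{Claude}
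\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsection*{Abstract}
K. Thas proved that a skew translation generalized quadrangle (STGQ) of odd order $(t,t)$ is symplectic, and began the classification of STGQs of general order. We study finite STGQs with arbitrary parameters, in every characteristic, and
\begin{itemize}
\item[--] we prove the Main Parameter Conjecture for all of them: the order is $(t,t)$ or $(t^2,t)$;
\item[--] we extend the classification from order $(t,t)$ to all STGQs with Property (*): the nonsquare ones are flock quadrangles, up to duality and translation duality;
\item[--] we prove the ``Zero, one or all'' conjecture, and show that in odd characteristic abelian line stabilizers imply (*).
\end{itemize}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a group of order $s^2t$, with $s,t>1$, and let $\bS$ be a normal subgroup of order $t$. Suppose that $G$ has $t+1$ subgroups $A_i$ ($i\in I$) of order $s$ such that, with $A_i^*:=A_i\bS$,
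\begin{equation}\label{K}
A_iA_j\cap A_k=1\quad\text{and}\quad A_i^*\cap A_j=1\qquad\text{for distinct } i,j,k.
\end{equation}
Which pairs $(s,t)$, and which groups, can occur? The Heisenberg groups $\hH_1(t)$ and $\hH_2(t)$ give examples with $s=t$ ($t$ odd) and with $s=t^2$.

The question comes from geometry. The $A_i$ and $A_i^*$ form a Kantor family, and their cosets describe a generalized quadrangle $\mS$ of order $(s,t)$. The group $G$ is an elation group about a point $x$, and $\bS$ is the full group of symmetries with center $x$. The pairs $(\mS^x,G)$ obtained in this way are the finite {\em skew translation generalized quadrangles} (STGQs). Together with their duals and Payne derivatives, they account for the known finite quadrangles other than $\hH(4,q^2)$ and its dual; see \cite{Central}.

\subsection{From square quadrangles to general parameters}

A classification programme for STGQs was set up by K. Thas in \cite{Central}; see also \cite{Note}. One of its goals is the {\em Main Parameter Conjecture} for STGQs. We prove it in full.

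\begin{maintheorem}[Parameters]\label{MT1}
A finite STGQ of order $(s,t)$ has $s=t$ or $s=t^2$.
\end{maintheorem}

An STGQ has {\em Property (*)} if each element of $G$ which fixes a point $y\sim x$, $y\neq x$, fixes all points of the line $xy$. Equivalently, $G/\bS$ is abelian \cite{Central}. Every {\em square} STGQ ($s=t$) has (*), since $G/\bS$ is then the translation group of an affine plane. So the next result extends the classification of square STGQs to arbitrary parameters.

\begin{maintheorem}[Classification]\label{MT2}
Let $(\mS^x,G)$ be a finite STGQ of order $(s,t)$ with {\rm (*)}. Then at least one of the following holds.
\begin{itemize}
\item[{\rm (i)}] $s=t$ is odd, and $\mS\cong\hW(t)$.
\item[{\rm (ii)}] $s=t$ is even, and $\mS$ is a translation generalized quadrangle (TGQ).
\item[{\rm (iii)}] $s=t^2$, $G\cong\hH_2(t)$, and $\mS$ is a flock quadrangle.
\item[{\rm (iv)}] $s=t^2$, $t$ is odd, and the point-line dual of $\mS$ is a TGQ whose egg is good at the element corresponding to $x$.
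\end{itemize}
\end{maintheorem}

The square cases (i) and (ii) are known, and we only quote them. The new assertion is that $s\neq t$ forces (iii) or (iv). By J. A. Thas \cite{III}, the translation dual of the TGQ in (iv) is the dual of a flock quadrangle. Hence every nonsquare STGQ with (*) comes from a flock.

The hypothesis (*) can be weakened. We say that (*) holds {\em at} $A_i^*$ if it holds for the elements of $A_i^*$, which means that $A_i^*\unlhd G$.

\begin{maintheorem}[Local criteria]\label{MT3}
A finite STGQ has {\rm (*)} as soon as
\begin{itemize}
\item[{\rm (i)}] {\rm (*)} holds at two different groups $A_i^*$, or
\item[{\rm (ii)}] $t$ is odd and all the $A_i$ are abelian.
\end{itemize}
\end{maintheorem}

Part (i) is the ``Zero, one or all'' conjecture of \cite{Central}.

\subsection{The known results}

The general restriction on the parameters known so far is the following.

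\begin{theorem}[Chen, see \cite{LEGQ}; Hachenberger \cite{Hach}]\label{par}
The parameters $s$ and $t$ of a finite STGQ are powers of one prime $p$.
\end{theorem}

Elation quadrangles with $t$ prime were classified by Bamberg, Penttila and Schneider \cite{BPS}. In \cite{Central}, the equality $s=t^2$ is obtained for STGQs without (*) that satisfy two additional hypotheses, and for nonsquare STGQs with (*) outside an exceptional case. The method there is to construct an ideal subquadrangle. Our proof of Main Theorem \ref{MT1} uses no subquadrangles.

The square case is settled by two theorems.

\begin{theorem}[K. Thas \cite{Central}; see also Ghinelli \cite{Ghi} and Bamberg, Glasby and Swartz \cite{BGS}]\label{odd}
If $(\mS^x,G)$ is an STGQ of odd order $(t,t)$, then $\mS\cong\hW(t)$, and the action of $G$ is equivalent to that of the standard elation group $\hH_1(t)$ on $\hW(t)$.
\end{theorem}

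\begin{theorem}[Feng \cite{Feng}, completing work of Ott]\label{even}
An STGQ of even order $(t,t)$ is a TGQ.
\end{theorem}

Finally, flock quadrangles can be recognized from their groups.

\begin{theorem}[K. Thas \cite{Isom}]\label{flock}
An elation quadrangle of order $(t^2,t)$ with elation group isomorphic to $\hH_2(t)$ is a flock quadrangle.
\end{theorem}

Theorems \ref{odd}--\ref{flock} are used only in \S\ref{class}, to identify the quadrangles in Main Theorem \ref{MT2}.

\subsection{Structure of the paper}

After the preliminaries, there are three parts.

\smallskip
I. We show that, outside the even square case, each nontrivial $G$-invariant linear character of $\bS$ is fully ramified in $G$. This determines the parameters when $p=2$. When $p$ is odd, a bound on partial congruence partitions shows that a counterexample to Main Theorem \ref{MT1} would have (*).

\smallskip
II. A nonsquare STGQ with (*) gives a ring of operators on a vector space of order $s$. We determine this ring, using a lemma on power sums, and deduce Main Theorems \ref{MT1} and \ref{MT2}.

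\smallskip
III. We derive Main Theorem \ref{MT3} from Part I, and say what remains open.

\section{Some preliminaries}

Throughout, $(\mS^x,G)$ is a finite STGQ of order $(s,t)$, with $\bS$, $A_i$, $A_i^*$ as in (\ref{K}). The points of $\mS$ are $x$, the cosets $gA_i^*$ and the elements of $G$. The lines are the cosets $gA_i$ and symbols $[A_i]$, where $[A_i]$ contains $x$ and the points $gA_i^*$. The other incidences are given by containment, and $G$ acts by left multiplication.

As $x$ is a regular point, $t\le s\le t^2$ by \cite[1.3.6 and 1.2.3]{PT}. By Theorem \ref{par}, $G$ is a $p$-group. We put
\[
r:=s/t,\qquad T:=G/\bS,\qquad B_i:=A_i^*/\bS\cong A_i .
\]
For $i\ne j$ we have $G=A_i^*A_j$ and $A_i^*\cap A_j^*=\bS$. So the $B_i$ form a {\em partial congruence partition} (PCP) of $T$: they have order $s=\sqrt{|T|}$ and meet pairwise trivially.

Let $C_i$ be the set of all conjugates of elements of $A_i^*\setminus\bS$. If $j\neq i$, every conjugate of $A_i^*$ has the form $(A_i^*)^a$ with $a\in A_j$, and so meets $A_j^*$ in $\bS$. Hence
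\begin{equation}\label{disj}
C_i\cap C_j=\emptyset\qquad (i\neq j).
\end{equation}
Since $[\bS,G]<\bS$, the group $\bS$ has a $G$-invariant linear character of order $p$.

We write $[g,h]=g^{-1}h^{-1}gh$. The group $\hH_n(t)$ is $\F_t^n\times\F_t\times\F_t^n$ with
\begin{equation}\label{law}
(u,\sigma,u')(v,\tau,v')=(u+v,\ \sigma+\tau+\beta(u',v),\ u'+v'),
\end{equation}
where $\beta$ is any nondegenerate $\F_t$-bilinear form. By $\Tr$ we denote the absolute trace of a finite field, and in odd characteristic $\eta$ is the quadratic character, with $\eta(0)=0$. We fix a primitive complex $p$-th root of unity $\zeta$.

\bigskip
\begin{center}{\bf PART I\\ STRUCTURE THEORY}\end{center}

\section{Characters of the elation group}

Let $\mX$ be the set of irreducible complex characters of $G$ whose kernel does not contain $\bS$. In a unitary representation affording $\chi\in\mX$, let $P_i:=s^{-1}\sum_{a\in A_i}a$ be the orthogonal projection onto the fixed space of $A_i$. Let $d_i(\chi)$ be its rank, and put $P:=\sum_iP_i$.

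\subsection{Divisibility lemma}

The first lemma is essentially due to Feng \cite[\S 2]{Feng}, as is the character $\Psi$ used after it.

\begin{lemma}\label{div}
For $\chi\in\mX$ we have $P_iP=(1+1/r)P_i$ for all $i$, and $r+1$ divides $\sum_id_i(\chi)$.
\end{lemma}

\pf
Fix $i$. By (\ref{K}), the sets $A_i^*$ and $A_i(A_j\setminus\{1\})$, $j\neq i$, are pairwise disjoint. By counting, they partition $G$. The normal subgroup $\bS$ has no nonzero fixed vectors, so the sums of the elements of $A_i^*$ and of $G$ act as zero. Therefore $sP_i(s\sum_{j\neq i}P_j-t)=0$, which is the first claim. Summing over $i$ gives $P^2=(1+1/r)P$. Taking the trace of $P$, we find $r\sum_id_i(\chi)=(r+1)\,\mathrm{rank}(P)$.
\eop

\subsection{Ramification}

The condition $p\nmid r+1$ below holds unless $s=t$ is even.

\begin{theorem}[Ramification]\label{ram}
Suppose that $p\nmid r+1$. Let $\theta\neq1$ be a $G$-invariant linear character of $\bS$, and let $\theta_i$ be its extension to $A_i^*$ which is trivial on $A_i$. Then $\chi_\theta:=\Ind_{A_i^*}^G\theta_i$ is irreducible and independent of $i$. It has degree $s$, it vanishes outside $\bS$, and $d_i(\chi_\theta)=1$ for all $i$.
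\end{theorem}

\pf
We first show that $d_i(\chi)\geq1$ for all $\chi\in\mX$ and all $i$. By Frobenius reciprocity,
\[
\pi_i:=\Ind_{A_i}^G1-\Ind_{A_i^*}^G1=\sum_{\chi\in\mX}d_i(\chi)\chi .
\]
By Lemma \ref{div}, $\sum_i\pi_i=(r+1)\Psi$ for a character $\Psi$. Each $\pi_j$ vanishes outside $\bS\cup C_j$, so (\ref{disj}) gives $\pi_i=(r+1)\Psi$ on $C_i$. Also $\pi_i(1)=st-s$, and $\pi_i=-s$ on $\bS\setminus\{1\}$. As $\chi$ sums to zero over $\bS$,
\[
|G|\,d_i(\chi)=\sum_{g\in G}\pi_i(g)\overline{\chi(g)}
=st\,\chi(1)+(r+1)\sum_{g\in C_i}\Psi(g)\overline{\chi(g)} .
\]
The last sum is an algebraic integer. If $d_i(\chi)=0$, then $r+1$ divides $st\,\chi(1)$, which is a power of $p$. This is impossible.

The constituents of $\Ind\,\theta_i$ lie over $\theta$, and an irreducible $\chi$ over $\theta$ occurs with multiplicity $d_i(\chi)$. For $i\neq j$ we have $G=A_i^*A_j^*$, and $\theta_i,\theta_j$ agree on $A_i^*\cap A_j^*=\bS$. By Mackey's formula,
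\[
\sum_{\chi\text{ over }\theta}d_i(\chi)d_j(\chi)=\langle\Ind\,\theta_i,\Ind\,\theta_j\rangle=1 .
\]
All terms are positive. So there is only one $\chi$ over $\theta$, and it equals $\Ind\,\theta_i$ for every $i$. It vanishes outside $\bS\cup C_i$ for every $i$, hence outside $\bS$.
\eop

\begin{corollary}\label{gap}
If $r>1$, then $t=r$ or $t\geq r^3$.
\end{corollary}

\pf
Lemma \ref{div}, applied to $\chi_\theta$, shows that $r+1$ divides $t+1$. Write $t=r^ku$, with $u<r$ a power of $p$. Then $r+1$ divides $(-1)^ku+1$, so $u=1$ and $k$ is odd.
\eop

\begin{corollary}\label{nondeg}
If $T$ is abelian in Theorem \ref{ram}, then $(g\bS,h\bS)\mapsto\theta([g,h])$ is a nondegenerate bicharacter of $T$.
\end{corollary}

\pf
Modulo $\ker\theta$, the group $\bS$ is central and contains all commutators, so we have a bicharacter. An element $g$ of its radical acts as a scalar in the representation affording $\chi_\theta$. Then $\chi_\theta(g)\neq0$, so $g\in\bS$.
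\eop

\subsection{Even characteristic}

We now adapt Neumann's parity argument for equiangular lines; see \cite{LS}.

\begin{theorem}\label{two}
If $p=2$ and $s\neq t$, then $s=t^2$.
\end{theorem}

\pf
Take $\theta$ of order $2$. Being induced from a $\pm1$-valued character, $\chi_\theta$ is afforded by real orthogonal matrices. Each $P_i$ is the projection onto the span of a real unit vector $v_i$. For $i\neq j$ we have $A_iA_j\cap\bS=1$, so
\[
\langle v_i,v_j\rangle^2=\mathrm{tr}(P_iP_j)=s^{-2}\sum_{a\in A_i,\,b\in A_j}\chi_\theta(ab)=1/s .
\]
By Lemma \ref{div}, $Pv_k=(1+1/r)v_k$. Taking the inner product with $v_i$, where $i\neq k$, gives
\[
\sum_{j\neq i,k}s\langle v_i,v_j\rangle\langle v_j,v_k\rangle=(1/r-1)\,s\,\langle v_i,v_k\rangle .
\]
The left side is a sum of $t-1$ terms $\pm1$, so it is odd. Its square is $(r-1)^2t/r$. Hence $t=r$.
\eop

\section{Large PCPs}

Hachenberger \cite{HachPCP} showed that a PCP in a group of order $p^{2n}$, $n\geq4$, has at most $(p^{n-1}-1)/(p-1)$ components unless the group is elementary abelian. We need a result which applies already to $p^{3n/4}+1$ components. No quadrangle is involved in this section.

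\begin{theorem}\label{pcp}
Let $p$ be odd, let $r>1$ and $t\geq r^3$ be powers of $p$, and put $s=rt$. A group $T$ of order $s^2$ having a PCP with $t+1$ components $B_i$ is abelian.
\end{theorem}

\pf
Suppose that $D:=[T,T]\neq1$. Put $R_i:=B_i\cap D$ and $\rho_i:=|R_i|$. We bound $\sum_i\rho_i$ from both sides.

\smallskip
{\em Step 1: an upper bound.} Let $X$ be the group of linear characters of $T$, and $X_i$ the subgroup of those trivial on $B_i$. Then $|X_i|=|T:B_iD|=|X|\rho_i/s$. We have $X_i\neq1$, as $B_i$ is a proper subgroup of a $p$-group. For $i\neq k$ we have $X_i\cap X_k=1$, as $T=B_iB_k$. So $\sum_i|X_i|\le|X|+t$. Also $|X|>t$, whence $|X|\geq3t$. Thus
\begin{equation}\label{upper}
\sum_i\rho_i\le s\,(1+t/|X|)\le 4s/3 .
\end{equation}

{\em Step 2: levels.} Choose normal subgroups $D=D_0>D_1>\cdots>D_n=1$ of $T$ with successive indices $p$. If $R_i\neq D$, the {\em level} of $i$ is the largest $j$ with $R_iD_j=D$. Then $\rho_i\geq p^j$, and $N_i:=R_iD_{j+1}$ is a subgroup of index $p$ in $D$ which is normalized by $B_i$. Modulo $D_{j+1}$, it is a complement in $D$ to the central subgroup $D_j/D_{j+1}$. So for a given level $j$ there are at most $|\mathrm{Hom}(D/D_j,\F_p)|\le p^j$ possibilities for $N_i$.

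Let $J$ be a set of at least two indices of level $j$ with the same group $N_i=N$, and put $m:=s/p^j$. We claim that
\begin{equation}\label{J}
|J|\le\min(d+1,\ m/d)\quad\text{for some power } d>1 \text{ of } p .
\end{equation}
Two of the $B_i$ normalize $N$, so $N\unlhd T$. The group $\overline T:=T/N$ has derived group $\overline D$ of order $p$. Let $Z$ be its center. Commutation makes $\overline T/Z$ a nondegenerate symplectic space over $\F_p$, say of order $d^2$.

For $i\in J$, the image $\overline B_i$ has order $s/\rho_i\le m$. It meets $\overline D$ trivially, so it is abelian. The spaces $\overline B_iZ/Z$ are therefore totally isotropic, and any two span $\overline T/Z$. So they have order $d$ and meet pairwise trivially, which gives $|J|\le d+1$. It also follows that the groups $Z_i:=\overline B_i\cap Z$ have order at most $m/d$, and that $Z=Z_iZ_k$ for $i\ne k$ in $J$.

Fix a nontrivial character of $\overline D$. A proportion $1/|Z_i|$ of its extensions to $Z$ is trivial on $Z_i$, and no extension is trivial on two of the $Z_i$. Hence $|J|\,d/m\le\sum_{i\in J}1/|Z_i|\le1$. This proves (\ref{J}).

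It follows that $|J|^2\le m$. This is clear if $|J|\le d$. If $|J|=d+1$, then $m/d\geq pd$, so $m\geq3d^2\geq(d+1)^2$. The same bound is trivial when $|J|=1$. So the number $n_j$ of indices of level $j$ satisfies
\begin{equation}\label{nj}
n_j\le p^j\sqrt{s/p^j}=\sqrt{sp^j}.
\end{equation}
If $R_i=D$ for some $i$, the other $t$ groups $R_k$ are trivial. Then $t\le n_0\le\sqrt s$, which is false. So every index has a level.

\smallskip
{\em Step 3: a lower bound.} Write $r=p^h$. Since $p^j\geq3r$ for $j>h$,
\begin{equation}\label{lower}
\sum_i\rho_i\geq\sum_jn_jp^j\geq3r(t+1)-\sum_{j=0}^hn_j(3r-p^j).
\end{equation}
The function $\phi(y):=\sqrt y\,(3-y)$ increases on $[0,1]$. By (\ref{nj}), the last sum in (\ref{lower}) is at most $\kappa r^2\sqrt t$, where $\kappa:=\sum_{k=0}^h\phi(3^{-k})$. Comparison with (\ref{upper}) gives $t<(3\kappa r/5)^2$.

We have $\kappa<3.6$ if $h=1$, $\kappa<4.6$ if $h=2$, and $\kappa<6$ if $h\geq3$. This gives $t<5r^2$, $t<8r^2$ and $t<13r^2$, respectively. As $t\geq r^3$, only $(r,t,s)=(3,27,81)$ remains.

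In that case $n_0\le9$. At level $1$, (\ref{J}) gives $|J|\le4$, so $n_1\le12$. By (\ref{lower}), $\sum_i\rho_i\geq252-72-72=4s/3$. So equality holds throughout (\ref{upper}) and (\ref{lower}). Thus $|X|=81$, and there are nine indices with $\rho_i=1$. For these $|X_i|=1$, contradicting Step 1.
\eop

\bigskip
\begin{center}{\bf PART II\\ STGQS WITH PROPERTY (*)}\end{center}

\section{Polynomial lemma}

The next lemma recognizes Baer sublines by their power sums. It is in the spirit of R\'edei's lacunary polynomials and of Blokhuis's theorem on sets with square differences \cite{Blo}.

\begin{lemma}\label{poly}
Let $p$ be odd, let $1<t<s$ be powers of $p$, and let $\Gamma\subseteq\F_s$ have size $t+1$. Suppose that
\[
S_k(a):=\sum_{c\in\Gamma\setminus\{a\}}(c-a)^{-k}=0
\]
for every $a\in\Gamma$ and every $k$ with $0<k<(s-1)/2$ whose base $p$ digits are all at most $(p-1)/2$. Then $s=t^2$, and $\Gamma$ is a Baer subline of $\PG(1,s)$.
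\end{lemma}

\pf
Let $f(X):=\prod_{c\in\Gamma}(X-c)$. Call a power $q\geq p$ of $p$ {\em admissible} if
\[
f(X)=Xg(X^q)+h(X^q)
\]
for some polynomials $g,h$. In that case $t=qd$ with $d=\deg g\geq\deg h$. As $f'=g(X^q)$ and $f$ has simple roots, $g$ and $h$ are coprime, and $g(a^q)\neq0$ for $a\in\Gamma$. With $R:=-h/g$ we have $a=R(a^q)$ for $a\in\Gamma$.

Since $S_1(a)=-f''(a)/(2f'(a))$, the polynomial $f''$ vanishes on $\Gamma$. So $f''=0$, and $p$ is admissible.

Suppose that $q$ is admissible and $q^2<s$. We show that $pq$ is admissible. Fix $a\in\Gamma$, and consider the power series
\[
w(Z):=\frac{R(a^q+Z^q)-R(a^q)}{Z}=R'(a^q)Z^{q-1}+\cdots .
\]
All its exponents are $\equiv-1\pmod q$, so $Zw'=-w$. We have $f(a+Z)/Z=g(a^q+Z^q)(1-w)$. Logarithmic differentiation gives
\[
\sum_{k\geq1}S_k(a)Z^k=-\frac{w}{1-w}=-\sum_{e\geq1}w^e .
\]
The exponents in $w^e$ are $\equiv-e\pmod q$ and at least $e(q-1)$. So only $e=(q+1)/2$ contributes to the exponent $k=(q^2-1)/2$, and $S_k(a)=-R'(a^q)^{(q+1)/2}$. The hypothesis applies to this $k$. Hence $h'g-hg'$ vanishes at the $t+1$ points $a^q$. Its degree is less than $2d\le t$, so it is zero. By coprimality $g'=h'=0$, and $pq$ is admissible.

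So there is an admissible $q$ with $q^2\geq s$, and $q\le t<s$. Raise $f(a)=0$ to the power $s/q$. This shows that each $a\in\Gamma$ is a root of $X^{s/q}\tilde g(X)+\tilde h(X)$, where the tilde raises the coefficients to the power $s/q$. Therefore
\[
qd+1\le s/q+d\le q+d .
\]
So $d=1$ and $s=q^2=t^2$. Now $R$ is a M\"obius transformation, and the semilinear map $z\mapsto R(z^t)$ fixes $\Gamma$ pointwise. In coordinates in which $\infty,0,1\in\Gamma$, this map is $z\mapsto z^t$. Hence $\Gamma$ is a Baer subline.
\eop

\section{Nonsquare STGQs with (*): structure}\label{star}

In this section $s>t$ and $T$ is abelian.

\subsection{Centrality}

Centrality under (*) is a result of \cite{Central}. We include a short proof based on Corollary \ref{nondeg}.

\begin{lemma}\label{central}
We have $\bS\le Z(G)$, and $[g,G]=\bS$ for all $g\notin\bS$. Both $\bS$ and $T$ are elementary abelian.
\end{lemma}

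\pf
Suppose that $[\bS,G]\neq1$. Let $N\unlhd G$ have index $p$ in $[\bS,G]$, and use bars for images in $H:=G/N$. Then $Z:=[\overline\bS,H]$ is central of order $p$. Put $C:=C_H(\overline\bS)$. Commutation embeds $H/C$ in $\mathrm{Hom}(\overline\bS/Z,Z)$, so $1<|H:C|<t$. As $[H,C,C]\le[\overline\bS,C]=1$, the three subgroups lemma shows that $[C,C]$ is central in $H$.

Take $g\in H\setminus C$, and identify $Z$ with $\langle\zeta\rangle$. Then $\theta(\sigma):=[\overline\sigma,g]$ is a nontrivial $G$-invariant linear character of $\bS$. It is trivial on $[C,C]$. So the image of $C$ in $T$ is totally isotropic for the bicharacter of Corollary \ref{nondeg}, and has index at least $s$. This contradicts $|H:C|<t$.

So $\bS$ is central, and Corollary \ref{nondeg} applies to all its nontrivial characters. This gives $[g,G]=\bS$ for $g\notin\bS$. Choosing $g\notin\bS$ with $g^p\in\bS$, we see that $\bS$ has exponent $p$. Then all $p$-th powers are central, and so lie in $\bS$.
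\eop

\subsection{Coordinates}

Label any three indices $\infty,0,1$, and put $I_0:=I\setminus\{\infty\}$. Let $V$ be an $\F_p$-space of order $s$. Choose isomorphisms $a:V\to A_0$ and $b:V\to A_\infty$ with $B_1=\{a(v)b(v)\bS\mid v\in V\}$. Write $\bS$ additively, and put
\[
(u,\sigma,u'):=a(u)\,\sigma\,b(u'),\qquad\beta(u,v):=[b(u),a(v)]\in\bS .
\]
The multiplication of $G$ is then given by (\ref{law}). For $c\in I_0$,
\[
A_c=\{(v,Q_c(v),M_cv)\mid v\in V\},
\]
where $M_c\in\End(V)$, $M_0=0$, $M_1=1$, and
\begin{equation}\label{Q}
Q_c(u+v)=Q_c(u)+Q_c(v)+\beta(M_cu,v).
\end{equation}
For a linear functional $\lambda:\bS\to\F_p$ put $\beta_\lambda:=\lambda\circ\beta$. We have the following properties.
\begin{itemize}
\item[(a)] $\beta$ is symmetric and $\beta(M_cu,v)=\beta(u,M_cv)$. Indeed, (\ref{Q}) is symmetric in $u$ and $v$, and $M_1=1$.
\item[(b)] $\beta_\lambda$ is nondegenerate for $\lambda\neq0$, by Lemma \ref{central}.
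\item[(c)] $M_c-M_{c'}$ is invertible for $c\neq c'$, since $B_c\cap B_{c'}=1$.
\item[(d)] For $v\neq0$, the map $c\mapsto Q_c(v)$ is a bijection $I_0\to\bS$, since $A_cA_\infty\cap A_{c'}=1$.
\item[(e)] If $p=2$, then $\beta(M_cv,v)=0$. If $p$ is odd, then $Q_c(v)=\frac12\beta(M_cv,v)+\ell_c(v)$ with $\ell_c$ additive. Both statements follow from (\ref{Q}).
\end{itemize}

Put $\mM:=\{M_c\mid c\in I_0\}$, and let $\mA$ be the ring generated by $\mM$. Fix a functional $\mu\neq0$, and define $y_\lambda\in\End(V)$ by
\begin{equation}\label{y}
\beta_\lambda(u,v)=\beta_\mu(y_\lambda u,v).
\end{equation}
The $y_\lambda$ form an additive group of order $t$ whose nonzero members are invertible. By (a), they are self-adjoint for $\beta_\mu$ and commute with $\mA$. The same construction works on any $\mA$-submodule on which all $\beta_\lambda$, $\lambda\neq0$, are nondegenerate.

\subsection{The irreducible case}

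\begin{proposition}\label{irr}
If $V$ is an irreducible $\mA$-module, then $s=t^2$ and $G\cong\hH_2(t)$.
\end{proposition}

\pf
The ring $F:=\End_\mA(V)$ is a finite field containing the $y_\lambda$, so $|F|\geq t$. As $|V|\le t^2$, we have $\dim_FV\le2$.

Suppose that $\dim_FV=2$. Then $s=t^2$ and $F=\{y_\lambda\}$. As $F$ is self-adjoint, $\beta_\mu=\Tr\circ\beta'$ for a nondegenerate $F$-bilinear form $\beta'$. Identify $\bS$ with $F$ so that $\lambda(\sigma)=\Tr(y_\lambda\sigma)$ for all $\lambda$. By (\ref{y}) we get $\beta=\beta'$, so $G\cong\hH_2(t)$.

It remains to exclude $V=F=\F_s$. In that case $\mA$ is a subfield of $F$, so $\mA=F$ by irreducibility. By (a), $\beta(u,v)=L(uv)$ for an additive surjection $L:F\to\bS$. If $p=2$, then (e) gives $L(v^2)=0$ for all $v$, which is absurd. So $p$ is odd.

Let $y\in F^\times$ be given by $\mu(\frac12L(v))=\Tr(yv)$. By (e), $\mu(Q_c(v))=\Tr(yM_cv^2+l_cv)$ for some $l_c\in F$. By (d), $\sum_c\zeta^{\mu(Q_c(v))}$ is $t$ if $v=0$, and is zero otherwise. So for each $z\in F$,
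\[
\sum_{c\in I_0}\ \sum_{v\in F}\zeta^{\Tr(y(M_c-z)v^2+l_cv)}=t .
\]
Let $\gamma$ be the quadratic Gauss sum of $F$, so that $\gamma^2=\pm s$. If $M_c=z$, the inner sum is $0$ or $s$. Otherwise it is $\eta(y(M_c-z))\gamma$ times a power of $\zeta$. Since $s$ divides $t^2$, we have $t/\gamma\in\mathbb Z[\zeta]$. Divide by $\gamma$ and reduce modulo $1-\zeta$. This eliminates the $l_c$, and shows that
\begin{equation}\label{const}
\sum_{c\in I_0}\eta(M_c-z)\bmod p\quad\text{is independent of } z\in F .
\end{equation}

The $B_i$ are one-dimensional subspaces of $T=F^2$, so they form a set $\Gamma$ of $t+1$ points of $\PG(1,s)$. Up to sign, the commutator map of $G$ is $L\circ\det$. Hence any other choice of the indices $\infty,0,1$ gives coordinates of the same form, with $V=F$, scalars $M_c$, and $\beta(u,v)$ an additive function of $uv$. So (\ref{const}) holds for each such choice.

As $t<s$, we can choose a coordinate on $\PG(1,s)$ for which $\Gamma\subseteq F$. If $a\in\Gamma$ is labelled $\infty$, then $M_c$ is a nonconstant affine function of $1/(c-a)$. By (\ref{const}), the polynomial
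\[
\sum_{c\in\Gamma\setminus\{a\}}\Big(\frac1{c-a}-Z\Big)^{(s-1)/2}
\]
is constant on $F$, so it is a constant polynomial. Thus $\binom{(s-1)/2}{k}S_k(a)=0$ for $0<k<(s-1)/2$. All base $p$ digits of $(s-1)/2$ equal $(p-1)/2$, so Lucas's theorem gives the hypothesis of Lemma \ref{poly}. Hence $\Gamma$ is a Baer subline. As $0,1\in\mM$, this means that $\mM=\F_t$, contradicting $\mA=F$.
\eop

\subsection{The reducible case}

Suppose that $U$ is a proper nonzero $\mA$-submodule of $V$. By (c), for a nonzero vector $u$ of $U$ or of $V/U$, the $t$ vectors $M_cu$ are distinct. As $s\le t^2$, we obtain the next lemma.

\begin{lemma}\label{sub}
In this situation $s=t^2$. Both $U$ and $V/U$ are irreducible of order $t$, and each equals $\mM u$ for any of its nonzero vectors $u$. \eop
\end{lemma}

We shall use the following theorem of Carlitz \cite{Car}. For $t$ odd, a permutation $\varphi$ of $\F_t$ which fixes $0$ and $1$, and satisfies $\eta(\varphi(a)-\varphi(b))=\eta(a-b)$ for all $a,b$, is a field automorphism.

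\begin{proposition}\label{red}
If $V$ is reducible, then $\mM$ is a field of order $t$. If moreover $p=2$, then $G\cong\hH_2(t)$.
\end{proposition}

\pf
Let $U$ be as above.

\smallskip
{\em Case $p$ odd.} Let $c\neq c'$ and put $q(v):=\frac12\beta((M_c-M_{c'})v,v)$. By (d), $Q_c-Q_{c'}$ has exactly one zero, so
\[
\sum_{\lambda\neq0}\ \sum_{v\in V}\zeta^{\lambda(Q_c(v)-Q_{c'}(v))}=t-s=-(t-1)t .
\]
Each $\lambda q$ is a nondegenerate quadratic form of even dimension over $\F_p$, so $\sum_v\zeta^{\lambda q(v)}=\pm t$. By completing the square, each inner sum above is this number times a power of $\zeta$. There are $t-1$ inner sums, so each equals $-t$. As $-1$ is not a power of $\zeta$,
\begin{equation}\label{minus}
\sum_{v\in V}\zeta^{\lambda q(v)}=-t\qquad(\lambda\neq0).
\end{equation}
Summing over all $\lambda$ shows that $0$ is the only zero of $q$.

So for $0\neq u\in U$ the $t$ elements $\beta(M_cu,u)$ are distinct, and $\beta(U,u)=\bS$. Thus all $\beta_\lambda$, $\lambda\neq0$, are nondegenerate on $U$. The $\beta_\mu$-orthogonal complement $U'$ of $U$ is again a proper nonzero submodule, so the same holds for $U'$, and $V=U\oplus U'$.

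Apply (\ref{y}) to $U$ and $U'$. Their $\mA$-endomorphism rings are then fields of order $t$. So we can identify both $U$ and $U'$ with $\F_t$, in such a way that $M_c$ acts by scalars $m_c$ and $m'_c$. Each of these runs through $\F_t$. By (a), on each summand $\beta_\mu$ has the form $\Tr(\delta uv)$ with $\delta\neq0$.

For $\lambda=\mu$, the sum (\ref{minus}) is now a product of two Gauss sums. It equals $\eta((m_c-m_{c'})(m'_c-m'_{c'}))$ times a constant independent of $c,c'$. So this sign is constant, and it is $1$ for $(c,c')=(1,0)$. By Carlitz's theorem, $m_c\mapsto m'_c$ is a field automorphism. Hence $\mM$ is a field.

\smallskip
{\em Case $p=2$.} By (e) and Lemma \ref{sub}, $\beta(U,U)=0$. So $U$ is its own $\beta_\mu$-orthogonal space, and (\ref{y}) gives $y_\lambda U\subseteq U$. The $y_\lambda$ induce $t$ distinct $\mA$-endomorphisms of $V/U$. So $V/U$ is one-dimensional over a field of order $t$, and $\mM$ induces each scalar exactly once.

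For $v\notin U$, the kernel of $\beta(\cdot,v)$ has order $t$ by (b), so it equals $\mM v$ by (e). It therefore maps bijectively onto $V/U$. Let $M$ be a sum $M_c+M_{c'}$ or a power $M_c^k$. By (a) and (e), $\beta(Mv,v)=0$ for all $v$. Let $M'\in\mM$ induce the same scalar on $V/U$ as $M$. Then $Mv=M'v$ for all $v\notin U$, so $M=M'$. Thus $\mM$ is closed under sums and powers. As one of its members induces a primitive element, $\mM$ is a field.

Let $v_1,v_2$ be an $\mM$-basis of $V$. By (a) and (e),
\[
\beta(a_1v_1+a_2v_2,\ b_1v_1+b_2v_2)=\beta((a_1b_2+a_2b_1)v_1,v_2).
\]
So the additive map $a\mapsto\beta(av_1,v_2)$ from $\mM$ to $\bS$ is onto, hence bijective. It identifies $\beta$ with a nondegenerate $\mM$-bilinear form, and $G\cong\hH_2(t)$.
\eop

\section{Parameters and classification}\label{class}

\subsection{Proof of Main Theorem \ref{MT1}}

Suppose that $t<s<t^2$, that is, $1<r<t$. By Theorem \ref{two}, $p$ is odd. By Corollary \ref{gap}, $t\geq r^3$, so $T$ is abelian by Theorem \ref{pcp}. Now Proposition \ref{irr} and Lemma \ref{sub} give $s=t^2$, a contradiction.
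\eop

\subsection{Proof of Main Theorem \ref{MT2}}

Recall that the {\em egg} of a TGQ of order $(t,t^2)$ consists of the $t^2+1$ subgroups of order $t$ in its Kantor family. It is {\em good} at a member if that member and any two others generate a subgroup containing exactly $t+1$ members; see \cite{TGQ}.

If $s=t$, apply Theorems \ref{odd} and \ref{even}. If $s=t^2$ and $G\cong\hH_2(t)$, Theorem \ref{flock} gives (iii). By Propositions \ref{irr} and \ref{red}, we may therefore suppose that $p$ is odd and that $F:=\mM$ is a field. Then $V=F^2$, and we identify $I_0$ with $F$, so that $M_c=c$. We prove (iv).

We first show that the maps $\ell_c$ of (e) vanish. For $0\neq w\in V$, let $G_w$ be the subgroup of all $(u,\sigma,u')$ with $u,u'\in Fw$. It has order $t^3$. The groups $A_i\cap G_w$ have order $t$ and satisfy (\ref{K}), so they define an STGQ of order $(t,t)$. By Theorem \ref{odd}, this Kantor family is isomorphic to the standard one of $\hH_1(t)$, which consists of $\{(0,0,u)\}$ and the groups $\{(u,cu^2/2,cu)\}$.

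The map $(u,\sigma,u')\mapsto(-u,\sigma,-u')$ is an automorphism of $\hH_1(t)$. It fixes the center elementwise and inverts the elements of each member of the standard family. So $G_w$ has an automorphism which fixes $\bS$ elementwise and inverts each $A_i\cap G_w$. Considering $i=0,\infty$, we see that it is given by the same formula in the coordinates of \S\ref{star}. As it preserves $A_c\cap G_w$, we get $Q_c(-w)=Q_c(w)$, that is, $\ell_c(w)=0$. Thus
\[
A_c=\{(v,\tfrac12\beta(cv,v),cv)\mid v\in V\}.
\]

We now proceed as for additive $q$-clans; compare \cite{Payne}. For $d\in F$ put
\[
\tau_d(u,\sigma,u'):=(u,\ \sigma+\tfrac12\beta(du,u),\ u'+du).
\]
This is an automorphism of $G$. It fixes $A_\infty^*$ elementwise and sends $A_c$ to $A_{c+d}$, so it acts on $\mS$. The group $E:=A_\infty^*\times\{\tau_d\mid d\in F\}$ is abelian of order $t^4$. It fixes $[A_\infty]$ pointwise. It is transitive on the $t^4$ lines $gA_c$, $c\in F$, which are the lines not meeting $[A_\infty]$. So the dual of $\mS$ is a TGQ with translation group $E$.

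Its egg consists of the stabilizers in $E$ of the points of the line $A_0$. The point $A_0^*$ is collinear with $x$ and has stabilizer $\bS$. An element $(0,\sigma,w)\tau_d$ fixes the point $(v,0,0)$ exactly when $w=-dv$ and $\sigma=\frac12\beta(dv,v)$. So the other members of the egg project onto the subspaces $F(-v,1)$ of $E/\bS=V\oplus F$. Any two of these span an $F$-plane, which contains exactly $t$ of them. Hence the egg is good at $\bS$.
\eop

\bigskip
\begin{center}{\bf PART III\\ LOCAL CRITERIA}\end{center}

\section{Local (*) and abelian factors}

Square STGQs have (*), so in this section $s>t$. Let $\theta$ be a nontrivial $G$-invariant linear character of $\bS$.

\subsection{Zero, one or all}

{\em Proof of Main Theorem \ref{MT3}(i)}.\quad
Suppose that $A_i^*\unlhd G$. As $\chi_\theta$ is induced from a linear character of $A_i^*$, its restriction to $A_i^*$ is a sum of linear characters. By Theorem \ref{ram}, its restriction to $A_i$ is the regular character. So $A_i$ is abelian. If this holds for two indices $i$ and $j$, then $T=B_i\times B_j$ is abelian.
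\eop

\subsection{Abelian factors}

A subgroup $N$ of $T$ {\em factorizes} if $N=(N\cap B_i)(N\cap B_j)$ for all $i\neq j$. The use of such subgroups, and in particular of $Z(T)$, goes back to Hachenberger \cite{Hach}; see also the appendix of \cite{Central}.

\begin{proposition}\label{fact}
If $p$ is odd and some normal subgroup $N$ of $T$ with $1<N<T$ factorizes, then $T$ is abelian.
\end{proposition}

\pf
The $B_i$ induce PCPs with $t+1$ components in $N$ and in $T/N$. So both groups have order at least $t^2$. As $|T|\le t^4$, both have order exactly $t^2$, and both are covered by their components. They are therefore translation groups of affine planes, and are abelian.

By (\ref{disj}), each $N\cap B_i$ is normal in $T$. So $N$ is the direct product of any two of these groups, and $N\cap Z(T)$ factorizes. This group is nontrivial, so it also has order $t^2$. Hence $N\le Z(T)$.

It follows that $\theta([\cdot,\cdot])$ defines a bicharacter on $N\times T$. The preimage of $N$ in $G$ inherits a Kantor family of type $(t,t)$. As $p$ is odd, Corollary \ref{nondeg} applies to it, so the bicharacter is nondegenerate on $N\times N$. Let $K\unlhd T$ be the annihilator of $N$. Then $T=N\times K$, and $K\cong T/N$ is abelian.
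\eop

{\em Proof of Main Theorem \ref{MT3}(ii)}.\quad
Let $z\in Z(T)$, and write $z=ab$ with $a\in B_i$ and $b\in B_j$. Then $a$ centralizes $B_i$, and $a=zb^{-1}$ centralizes $B_j$. So $a$ and $b$ are central, and $Z(T)$ factorizes. If $T$ were not abelian, Proposition \ref{fact} with $N=Z(T)$ would give a contradiction.
\eop

\begin{remark}[What remains open]{\rm
The STGQs not covered by Main Theorem \ref{MT2} have order $(t^2,t)$, and satisfy (*) at no more than one $A_i^*$. For even $t$ they exist: the dual Suzuki--Tits quadrangles are examples \cite{Central}. We do not know whether any exist for odd $t$, and we have not proved the Centrality conjecture of \cite{Central} for this remaining class.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{BGS} J. Bamberg, S. P. Glasby and E. Swartz, AS-configurations and skew-translation generalised quadrangles, {\em J. Algebra} {\bf 421} (2015), 311--330.

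\bibitem{BPS} J. Bamberg, T. Penttila and C. Schneider, Elation generalized quadrangles for which the number of lines on a point is the successor of a prime, {\em J. Aust. Math. Soc.} {\bf 85} (2008), 289--303.

\bibitem{Blo} A. Blokhuis, On subsets of $GF(q^2)$ with square differences, {\em Indag. Math.} {\bf 46} (1984), 369--372.

\bibitem{Car} L. Carlitz, A theorem on permutations in a finite field, {\em Proc. Amer. Math. Soc.} {\bf 11} (1960), 456--459.

\bibitem{Feng} T. Feng, On finite generalized quadrangles of even order, arXiv:2206.11437.

\bibitem{Ghi} D. Ghinelli, Characterization of some 4-gonal configurations of Ahrens--Szekeres type, {\em European J. Combin.} {\bf 33} (2012), 1557--1573.

\bibitem{HachPCP} D. Hachenberger, On a combinatorial problem in group theory, {\em J. Combin. Theory Ser. A} {\bf 64} (1993), 79--101.

\bibitem{Hach} D. Hachenberger, Groups admitting a Kantor family and a factorized normal subgroup, {\em Des. Codes Cryptogr.} {\bf 8} (1996), 135--143.

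\bibitem{LS} P. W. H. Lemmens and J. J. Seidel, Equiangular lines, {\em J. Algebra} {\bf 24} (1973), 494--512.

\bibitem{Payne} S. E. Payne, An essay on skew translation generalized quadrangles, {\em Geom. Dedicata} {\bf 32} (1989), 93--118.

\bibitem{PT} S. E. Payne and J. A. Thas, {\em Finite Generalized Quadrangles}, second edition, European Mathematical Society, 2009.

\bibitem{III} J. A. Thas, Generalized quadrangles of order $(s,s^2)$, III, {\em J. Combin. Theory Ser. A} {\bf 87} (1999), 247--272.

\bibitem{TGQ} J. A. Thas, K. Thas and H. Van Maldeghem, {\em Translation Generalized Quadrangles}, World Scientific, 2006.

\bibitem{LEGQ} K. Thas, {\em A Course on Elation Quadrangles}, European Mathematical Society, 2012.

\bibitem{Isom} K. Thas, Isomorphisms of groups related to flocks, {\em J. Algebraic Combin.} {\bf 36} (2012), 111--121.

\bibitem{Note} K. Thas, Classification of skew translation generalized quadrangles, I, {\em Discrete Math. Theor. Comput. Sci.} {\bf 17}:1 (2015), 89--96.

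\bibitem{Central} K. Thas, Central aspects of skew translation quadrangles, I, {\em J. Algebraic Combin.} {\bf 48} (2018), 429--479; arXiv:1406.4002.

\end{thebibliography}

\end{document}
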